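# Wiener's lemma, the Choquet–Deny theorem, and the growth of locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compactly generated locally compact group. We prove that $L^1(G,B)$ is spectral invariant in $B\rtimes G$ for every C\*-dynamical system if and only if $G$ has polynomial growth. This is also equivalent to the Choquet–Deny theorem for all absolutely continuous measures on $G$. The main step is to show that a noncompact totally disconnected group with a Liouville random walk has an infinite discrete quotient. In particular, every nondiscrete, compactly generated, topologically simple, totally disconnected locally compact group has exponential growth.

## 1. Introduction

Groups are locally compact and Hausdorff, $m$ is left Haar measure, and $m(Eg)=\Delta(g)m(E)$. We write *tdlc* for totally disconnected locally compact. The *growth* of a compactly generated group is that of $m(U^n)$, where $U$ is a compact symmetric generating neighbourhood of $1$.

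A dense subalgebra of a Banach algebra is *spectral invariant* if its elements have the same spectra in both algebras. The group $G$ is *Hermitian* if $L^1(G)$ is spectral invariant in $C^*(G)$, or equivalently if self-adjoint elements of $L^1(G)$ have real spectrum.

A function $h$ is *$\mu$-harmonic* if $h(g)=\int h(gs)\,d\mu(s)$ for all $g$. The probability measure $\mu$ is *Liouville* if all bounded continuous $\mu$-harmonic functions are constant. We consider the following form of the Choquet–Deny theorem.

**(CD)** For every absolutely continuous probability measure $\mu$ on $G$, every bounded $\mu$-harmonic function satisfies $h(gs)=h(g)$ for all $g\in G$ and $s\in\operatorname{supp}\mu$.

### Previous results

Let $G$ be compactly generated of polynomial growth. Schweitzer [Sc] proved that the polynomially weighted algebras $L^1(G,B,\tau^q)$ are spectral invariant in $B\rtimes G$, and deduced spectral invariance of smooth crossed products. His proof needs $q>0$: the last inequality in the proof of [Sc, Theorem 7.11] gives nothing when $q=0$. Without weights, the result was known for $B=\mathbb C$ (Losert [Lo2]). For general $B$ it was known for special groups, such as discrete, nilpotent and compact ones [LP, FJM, Fl].

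Jaworski [Ja] proved that compactly generated groups of polynomial growth satisfy (CD), and proved the converse for almost connected groups. See [JR] for further special cases, and [JR, BF] for the different problem of singular measures.

For finitely generated *discrete* groups the converses are now known. Such a group is virtually nilpotent if it satisfies (CD), by Frisch, Hartman, Tamuz and Vahidi Ferdowsi [FHTV], or if it is Hermitian, by Omland [Om].

### New results

**Theorem A.** *For a compactly generated locally compact group $G$, the following are equivalent.*

1. *$G$ has polynomial growth.*
2. *$L^1(G,B)$ is spectral invariant in $B\rtimes G$ for every continuous action of $G$ on a C\*-algebra $B$.*
3. *The same holds for every commutative $B$.*
4. *$G$ is Hermitian and has subexponential growth.*
5. *$G$ satisfies* (CD).

The implications (1)⇒(4) and (1)⇒(5) are the theorems of Losert and Jaworski. The implication (1)⇒(2), and the implications from (2)–(5) back to (1), are new in this generality. The growth hypothesis in (4) cannot be dropped, because affine groups of local fields are Hermitian [Ca]. In (5) one can neither allow singular measures nor restrict to generating measures [JR].

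The main obstacle is the class $\mathscr S$ of nondiscrete, compactly generated, topologically simple tdlc groups. These have no nontrivial discrete or Lie quotients. Whether a group in $\mathscr S$ can be amenable is a well-known problem [CM2], with a negative answer under additional local hypotheses [CRW]. Polynomial growth was excluded in [Tr, Lo1], but to our knowledge intermediate growth had not been excluded.

**Theorem B.** *Let $G$ be a noncompact tdlc group and $K$ a compact open subgroup. Let $\mu$ be a symmetric, $K$-bi-invariant probability measure whose support is compact and generates $G$. If $\mu$ is Liouville, then $G$ has an infinite discrete quotient.*

*In particular, no such measure on a group in $\mathscr S$ is Liouville, and every group in $\mathscr S$ has exponential growth.*

The kernel of the discrete quotient cannot be required to be compact, even in subexponential growth: Cornulier [Co] disproved Trofimov's conjecture to that effect. Nevertheless, intermediate growth always comes from a discrete group.

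**Theorem C.** *A compactly generated locally compact group of intermediate growth has a compactly generated open normal subgroup with a discrete quotient of intermediate growth.*

The growth of this quotient is at most that of the original group. So every gap theorem between polynomial and intermediate growth for finitely generated groups holds for all compactly generated locally compact groups. By passing to automorphism groups, it also holds for all connected, locally finite, vertex-transitive graphs.

The proof of Theorem B has two parts. In Section 2, an entropy argument along a chain of compact subgroups gives a Faber–Krahn inequality for operators in any unitary representation. In Section 3 we apply this inequality to the covariance of a harmonic cocycle and obtain a nonconstant $L^2$-bounded martingale. The use of this covariance is inspired by Ozawa's proof of Gromov's theorem [Oz].

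We use two standard facts about a second countable group $G$ and a probability measure $\mu$ that has a continuous, compactly supported density and whose support generates $G$ as a semigroup. First, if $\mu$ is Liouville, then $G$ is amenable. Second, let $\varphi_n$ be the density of $\mu^{*n}$ and put $H_n=-\int\varphi_n\log\varphi_n\,dm$. The *entropy criterion* [Av, De] says that

$$\mu\text{ is Liouville}\iff H_n/n\to0. \tag{1.1}$$

Since $H_n\le\log m((\operatorname{supp}\mu)^n)$, subexponential growth implies that $\mu$ is Liouville.

## 2. A Faber–Krahn inequality for unitary representations

In this section $G$ is a compactly generated tdlc group that is **noncompact and nondiscrete, and all of whose nontrivial closed normal subgroups are cocompact**.

Fix a compact open subgroup $K$ and a compact generating set $S=KSK=S^{-1}\supset K$. Let $X=G/K$ be the connected, locally finite graph with edges $\{gK,gsK\}$, $s\in S$. Put $o=K$ and $|g|=d(o,go)$. Let $K_r$ be the pointwise stabilizer of the ball $B(o,r)$. The compact normal subgroup $\bigcap_rK_r$ of $G$ is trivial. So the open normal subgroups $K_r$ of $K$ form a neighbourhood basis at $1$.

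**Lemma 2.1.** *There are $k\in K\setminus\{1\}$, an integer $D$, and elements $g_0=1,g_1,g_2,\dots$ in the abstract normal closure $M$ of $k$ in $G$, such that*

$$k_i:=g_i^{-1}kg_i\in K_i,\qquad |g_i|\le i+D,\qquad |g_{i+1}^{-1}g_i|\le 2D+1 .$$

*Proof.* Since $G$ is nondiscrete, $K_r\ne K_{r+1}$ for arbitrarily large $r$. An element $h\in K_r\setminus K_{r+1}$ moves a vertex $y$ at distance $r+1$ from $o$. If $y,x_0,\dots,x_r=o$ is a geodesic, then $h$ fixes every ball $B(x_i,i)$ pointwise.

Translate this configuration so that $x_0=o$, and take a subsequential limit as $r\to\infty$. We obtain an infinite path $x_0,x_1,\dots$ and an element $k$ that moves a neighbour of $x_0$ and fixes every $B(x_i,i)$ pointwise.

The closure of $M$ is cocompact and has the same orbits on $X$ as $M$. Hence there is $D$ such that every vertex lies within distance $D$ of every $M$-orbit. Translate again so that $x_D=o$; this replaces $k$ by a conjugate and does not change $M$. Choose $g_i\in M$ with $g_0=1$ and $d(g_io,x_{i+D})\le D$. Then $k$ fixes $B(g_io,i)$ pointwise, and all three assertions follow. ∎

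Let $Q$ be the closed normal subgroup of $K$ generated by all the $k_i$. Let $\pi$ be a continuous unitary representation of $G$. For a compact subgroup $W$, write $p_W$ for the projection onto the $W$-fixed vectors, and put $q=1-p_Q$. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**Proposition 2.2.** *There is a constant $C$, independent of $\pi$, with the following property. If $A$ is a self-adjoint Hilbert–Schmidt operator commuting with $\pi(K)$, and $qA$ has finite rank $n\ge1$, then*

$$\|qA\|_2\le C\log(2n)\,\partial(A),\qquad\text{where }\ \partial(A)=\max_{s\in S}\|[\pi(s),A]\|_2 .$$

*Proof.* Write $\partial=\partial(A)$, so that $\|[\pi(g),A]\|_2\le|g|\partial$ for all $g$. For a compact subgroup $W$, define

$$\beta(g,W)=\inf\{\|(\pi(g)-x)A\|_2:\ x\in\pi(W)'',\ \|x\|\le1\}.$$

This decreases when $W$ increases. We have

$$\begin{aligned}\beta(gh,W)&\le\beta(g,W)+\beta(h,W)+2|h|\partial,\\ \beta(hgh^{-1},hWh^{-1})&\le\beta(g,W)+2|h|\partial.\end{aligned}\tag{2.1}$$

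The first inequality follows from

$$(\pi(gh)-xy)A=(\pi(g)-x)A\pi(h)+(\pi(g)-x)[\pi(h),A]+x(\pi(h)-y)A.$$

The second follows by moving $\pi(h)^{-1}$ past $A$. Taking adjoints also shows that $\beta(k^{-1},W)=\beta(k,W)$ when $W\le K$.

Put $t_i=g_{i+1}^{-1}g_i\in M$, so that $k_{i+1}=t_ik_it_i^{-1}$. The $t_i$ have bounded length, so they all lie in $KF$ for some finite set $F\subset M$. Below, the constants $C_1,C_2,\dots$ do not depend on $\pi$ or $A$.

**Step 1. We show that**

$$\|qA\|_2^2\le C_1\sum_{t\in F}\beta(t,K)^2. \tag{2.2}$$

Let $P_\tau$, $\tau\in\widehat K$, be the isotypic projections. They commute with $A$ and with $\pi(K)''$. Hence

$$\beta(t,K)^2\ge\sum_\tau\|(1-P_\tau)\pi(t)P_\tau A\|_2^2. \tag{2.3}$$

Since $Q$ is normal in $K$, the projection $q$ is the sum of those $P_\tau$ for which $\tau$ is nontrivial on $Q$. Fix such a $\tau$. Its kernel is open and $k_i\to1$, so there is $i$ with $k_i\notin\ker\tau$ and $k_{i+1}\in\ker\tau$. Choose $t\in F$ with $t_i\in Kt$, and set

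$$K^t=K\cap t^{-1}Kt,\qquad \Lambda=K\cap t^{-1}(\ker\tau)t .$$

Then $\Lambda$ is normal in $K^t$ and contains $k_i$. In the space of $\tau$, the orthogonal complement of the $\Lambda$-fixed vectors is therefore nonzero and $K^t$-invariant. Its $K$-translates span the whole space, so its dimension is at least $\dim\tau/[K:K^t]$.

The group $t\Lambda t^{-1}$ fixes the range of $P_\tau$ pointwise, so $P_\tau\pi(t)=P_\tau\pi(t)p_\Lambda$. Thus $\|P_\tau\pi(t)P_\tau A\|_2\le\|p_\Lambda P_\tau A\|_2$. On the $\tau$-isotypic component, $A$ has the form $1\otimes A_\tau$. It follows that

$$\|(1-P_\tau)\pi(t)P_\tau A\|_2^2\ge\|(1-p_\Lambda)P_\tau A\|_2^2\ge\frac{\|P_\tau A\|_2^2}{[K:K^t]} .$$

Summing over $\tau$ and using (2.3) gives (2.2).

**Step 2. We move the estimate deep into $K$.**

Write each $t\in F$ as a product of conjugates $hk^{\pm1}h^{-1}$. Choose $L\ge1$ so that $hK_Lh^{-1}\subset K$ for the finitely many $h$ that occur. By (2.1) and (2.2),

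$$\|qA\|_2\le C_2\big(\beta(k,K_L)+\partial\big).$$

Put $\ell=D+L$ and $Q_j=Q\cap K_{j\ell}$. These form a decreasing chain of normal subgroups of $K$, with $Q_0=Q$ and $k_{j\ell}\in Q_j$. Since $|g_{j\ell}|\le j\ell+D$, we have $Q_{j+1}\subset g_{j\ell}^{-1}K_Lg_{j\ell}$. Conjugating by $g_{j\ell}$ in (2.1) gives, for every $j\ge0$,

$$\|qA\|_2\le C_3\big(\beta_j+(j+1)\partial\big),\qquad\text{where }\ \beta_j=\beta(k_{j\ell},Q_{j+1}). \tag{2.4}$$

**Step 3. We show that, for every $J\ge1$,**

$$\sum_{j<J}\beta_j^2\le\big(4+2\sqrt{J\log n}\,\big)\|qA\|_2^2. \tag{2.5}$$

Let $E$ be the range of $qA$. It is $K$-invariant and has dimension $n$. The group $K$ acts by left multiplication on the Hilbert space $\operatorname{End}(E)$, which has dimension $n^2$ and contains the unit vector $\xi=qA/\|qA\|_2$. Let $\mathcal N_j$ be the algebra spanned by $\pi(Q_j)|_E$, and put

$$u_j=\pi(k_{j\ell})|_E,\qquad \delta_j=\operatorname{dist}(u_j\xi,\ \mathcal N_{j+1}\xi).$$

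Consider the following density matrices on $\operatorname{End}(E)$, defined using normalized Haar measure:

$$\rho_j=\int_{Q_j}|\pi(w)\xi\rangle\langle\pi(w)\xi|\,dw .$$

Let $\Pi$ be the projection onto $\mathcal N_{j+1}\xi$. It commutes with $Q_{j+1}$, and $k_{j\ell}$ normalizes $Q_{j+1}$. Therefore

$$\operatorname{tr}(\Pi\rho_{j+1})=1,\qquad \operatorname{tr}(\Pi u_j\rho_{j+1}u_j^*)=\|\Pi u_j\xi\|^2=1-\delta_j^2 .$$

So $\|\rho_{j+1}-u_j\rho_{j+1}u_j^*\|_1\ge2\delta_j^2$. As $u_j$ commutes with $\rho_j$, this gives $\|\rho_{j+1}-\rho_j\|_1\ge\delta_j^2$.

Write $\mathsf S(\rho)=-\operatorname{tr}\rho\log\rho$. The matrix $\rho_j$ is the $Q_j$-average of $\rho_{j+1}$, so $\operatorname{tr}\rho_{j+1}\log\rho_j=\operatorname{tr}\rho_j\log\rho_j$. The quantum Pinsker inequality [OP] now yields

$$\mathsf S(\rho_j)-\mathsf S(\rho_{j+1})=\operatorname{tr}\rho_{j+1}(\log\rho_{j+1}-\log\rho_j)\ge\tfrac12\|\rho_{j+1}-\rho_j\|_1^2\ge\tfrac12\delta_j^4 .$$

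Since $0\le \mathsf S\le2\log n$, we conclude that

$$\sum_j\delta_j^4\le4\log n. \tag{2.6}$$

It remains to compare $\beta_j$ with $\delta_j$. The functional $x\mapsto\operatorname{tr}(x\xi^2)$ is a faithful trace on $\mathcal N_0$, because $\xi$ commutes with $\mathcal N_0$ and is invertible on $E$. Thus $\delta_j=\|(u_j-x)\xi\|_2$, where $x$ is the trace-preserving conditional expectation of $u_j$ onto $\mathcal N_{j+1}$. In particular $\|x\|\le1$.

Lift $x$ to a contraction $\tilde x\in\pi(Q_{j+1})''$, and write $p_j=p_{Q_j}$. Then $y=\tilde x(1-p_{j+1})+p_{j+1}$ is a contraction in $\pi(Q_{j+1})''$. Decompose $(\pi(k_{j\ell})-y)A$ along the three projections $p_j$, $p_{j+1}-p_j$ and $1-p_{j+1}$. The first component vanishes, and the third projection is at most $q$. Hence

$$\beta_j^2\le4\|(p_{j+1}-p_j)A\|_2^2+\delta_j^2\|qA\|_2^2 .$$

The projections $p_{j+1}-p_j$ are mutually orthogonal and lie under $q$. Summing over $j<J$, and using (2.6) with the Cauchy–Schwarz inequality, proves (2.5).

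**Conclusion.** Take $J=\lceil C_4\log(2n)\rceil$ with $C_4$ large. By (2.5), some $j<J$ satisfies $C_3\beta_j\le\frac12\|qA\|_2$. Then (2.4) gives $\|qA\|_2\le2C_3J\partial$. ∎

## 3. Proof of Theorem B

**Reduction.** Put $S=K\cup\operatorname{supp}\mu$ and form the graph $X$ as above. A closed normal subgroup $N$ is cocompact exactly when $B(o,r+1)\subset N\cdot B(o,r)$ for some $r$. This condition involves only finitely many elements of $N$, and a subgroup has the same orbits as its closure. By Zorn's lemma, there is therefore a maximal closed normal subgroup that is not cocompact.

Pass to the quotient by this subgroup. The hypotheses on $K$ and $\mu$ persist. If the quotient is discrete, we are done. So assume that $G$ is as in Section 2. We derive a contradiction.

**A harmonic cocycle.** This construction is standard; compare [Sh, Oz]. The group $G$ is amenable and noncompact. So, for the regular representation $\lambda$, the number $1$ belongs to the spectrum of $\lambda(\mu)$ but is not an eigenvalue. Choose $\epsilon_i\to0$ and unit vectors $v_i$ in the spectral subspaces for $[1-2\epsilon_i,1-\epsilon_i]\subset(0,1)$. These vectors are $K$-fixed. The cocycles $b_i(g)=\epsilon_i^{-1/2}(\lambda(g)v_i-v_i)$ satisfy

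$$2\le\int\|b_i\|^2d\mu\le4,\qquad \Big\|\int b_i\,d\mu\Big\|\le2\epsilon_i^{1/2}.$$

Both integrals are finite sums. Taking an ultralimit and rescaling gives a unitary representation $\pi$ and a map $b$ with

$$b(gh)=b(g)+\pi(g)b(h),\qquad b|_K=0,\qquad \int b\,d\mu=0,\qquad\int\|b\|^2d\mu=1 .$$

Restrict $\pi$ to the closed span $H$ of $b(G)$. It is continuous there, since $K\cap gKg^{-1}$ fixes $b(g)$.

**The Green operator.** Put

$$\Phi(Y)=\int\pi(s)Y\pi(s)^*d\mu(s),\qquad \Gamma=\int|b(s)\rangle\langle b(s)|\,d\mu(s).$$

For $\frac12\le\theta<1$, let $\Sigma=\sum_{j\ge0}\theta^j\Phi^j(\Gamma)$. The operators $\Gamma$ and $\Sigma$ are positive, of trace class, and commute with $\pi(K)$. Moreover $\operatorname{tr}\Gamma=1$ and $(1-\theta\Phi)\Sigma=\Gamma$. We claim that

$$\|q\Sigma\|\le C',\qquad\text{with $C'$ independent of }\theta. \tag{3.1}$$

The proof is an operator version of the classical level-set argument for transience.

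Let $f:[0,\infty)\to[0,\gamma]$ be nondecreasing and $1$-Lipschitz, with $f(0)=0$. Put $A=f(\Sigma)$. Since $\mu$ is symmetric,

$$\gamma\ge\operatorname{tr}(\Gamma A)=(1-\theta)\operatorname{tr}(\Sigma A)+\frac\theta2\int\big\langle[\pi(s),\Sigma],[\pi(s),A]\big\rangle\,d\mu(s).$$

In an eigenbasis of $\Sigma$, with eigenvalues $\sigma_a$, the integrand equals

$$\sum_{a,c}|\pi(s)_{ac}|^2(\sigma_a-\sigma_c)\big(f(\sigma_a)-f(\sigma_c)\big)\ \ge\ \|[\pi(s),A]\|_2^2 .$$

The right side is constant on each of the finitely many $K$-double cosets in $S$, and vanishes on $K$. Hence $\partial(A)^2\le C_5\gamma$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $q\Sigma$, padded with zeros if necessary. They tend to $0$. Given $n$, take

$$\gamma=\lambda_n-\lambda_{2n},\qquad f(x)=\min\{(x-\lambda_{2n})_+,\gamma\}.$$

Then $qA=f(q\Sigma)$ has rank less than $2n$, and $\|qA\|_2^2\ge n\gamma^2$. Proposition 2.2 gives $n\gamma^2\le C_6\gamma\log^2(4n)$. Thus

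$$\lambda_n-\lambda_{2n}\le C_6\frac{\log^2(4n)}{n}.$$

Summing over $n=1,2,4,\dots$ proves (3.1).

**The contradiction.** Let $(Z_n)$ be the right random walk with step law $\mu$, started at $1$. For $\eta\in qH$, the function $u(g)=\langle b(g),\eta\rangle$ is harmonic. Martingale increments are orthogonal, so letting $\theta\to1$ in (3.1) gives

$$\mathbb E|u(Z_n)|^2=\sum_{j<n}\langle\Phi^j(\Gamma)\eta,\eta\rangle\le C'\|\eta\|^2 .$$

The walk reaches every vertex of $X$ with positive probability. Therefore, for every $g$, the martingale $u(gZ_n)$ is bounded in $L^2$. It converges to a random variable $Y_g$ with mean $u(g)$.

For bounded continuous $\psi$, the function $g\mapsto\mathbb E\psi(Y_g)$ is bounded and harmonic, hence constant. So the law of $Y_g$ does not depend on $g$, and $u\equiv u(1)=0$. Since $b(G)$ spans $H$, this proves that $q=0$.

In particular $\pi(k)=1$. Also $b(k)=0$. The kernel of the affine action $v\mapsto\pi(g)v+b(g)$ is thus nontrivial, hence cocompact, and so $b$ is bounded. This contradicts $\mathbb E\|b(Z_n)\|^2=n$, and proves the first assertion.

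A group in $\mathscr S$ is noncompact, second countable, and has no infinite discrete quotient. The remaining assertions follow from the first and (1.1). ∎

## 4. From discrete groups to locally compact groups

A *bounded series* of $G$ is a chain $1=N_0\le\dots\le N_r=G$ of closed normal subgroups in which each factor is of one of two kinds:

- a compact group;
- $\mathbb R^d$ or $\mathbb Z^d$, with $G$ acting through a relatively compact subgroup of $GL_d(\mathbb R)$.

The following lemma is well known; compare [Gu, Lo2].

**Lemma 4.1.** *A group with a bounded series has polynomial growth.*

*Proof.* Choose increasing compact symmetric generating neighbourhoods $\Omega_i$ of $1$ in $N_i$, whose images in $N_i/N_{i-1}$ are $G$-invariant. There is $C$ such that $s\Omega_is^{-1}\subset\Omega_i\Omega_{i-1}^C$ for all $s\in\Omega_r$. By induction on $i$, there are polynomials $p_i$ with $g\Omega_ig^{-1}\subset\Omega_i^{p_i(n)}$ for all $g\in\Omega_r^n$.

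In a compact group, in $\mathbb R^d$ or in $\mathbb Z^d$, a relation of length $n$ is a product of $O(n^2)$ relations of bounded length, conjugated by words of length $O(n)$. Hence $\Omega_i^{2n}\cap N_{i-1}\subset\Omega_{i-1}^{p(n)}$ for some polynomial $p$. By Weil's integration formula, the measure of $\Omega_i^n$ is at most the measure of this intersection times the measure of the image of $\Omega_i^n$ in $N_i/N_{i-1}$. Induction on $i$ finishes the proof. ∎

Let $\mathcal T$ be the class of compactly generated groups that have subexponential growth or satisfy (CD). Each of these two properties passes to quotients and to compactly generated open subgroups. For (CD), lift the measure in the first case, and extend harmonic functions by zero in the second.

**Lemma 4.2.** *Let $G\in\mathcal T$ be second countable.*

(a) *Every measure as in (1.1) is Liouville, and $G$ is amenable and unimodular.*

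(b) *If $N$ is open and normal and $G/N$ is virtually nilpotent, then $N$ is compactly generated.*

*Proof.* (a) Only unimodularity needs an argument. Right translation by $s$ adds $\log\Delta(s)$ to the entropy of a density. By concavity, $H_{n+1}\ge H_n+\int\log\Delta\,d\mu$. If $\Delta\not\equiv1$, we can choose $\mu$ making this integral positive, which contradicts (1.1).

(b) We adapt the argument of Milnor and Rosset. First we show that $aP\cap cP\ne\emptyset$ whenever $P$ is an open subsemigroup and $a,c\in P$. Suppose not.

The sets $wP$, for the $2^n$ words $w$ of length $n$ in $a$ and $c$, are then disjoint. So $G$ has exponential growth. Next take an absolutely continuous $\mu$ supported in $P$, with $a,c\in\operatorname{supp}\mu$. The increasing limit $h(g)=\lim_n\mu^{*n}(g^{-1}aP)$ is harmonic, with $h(a)=1$ and $h(c)=0$. So (CD) also fails, a contradiction.

Since $G/N$ is virtually polycyclic, it suffices to treat $G/N\cong\mathbb Z$. Let $t$ lift a generator. There is a compact neighbourhood $V$ of $1$ in $N$ such that the sets $V_i=t^iVt^{-i}$, $i\in\mathbb Z$, generate $N$. Put $N_+=\langle V_i:i\ge0\rangle$. Then $P=\bigcup_{n\ge1}N_+t^n$ is an open subsemigroup.

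For $v\in V$, the relation $vtP\cap tP\ne\emptyset$ gives $v\in tN_+t^{-1}$. By compactness, $V\subset\langle V_1,\dots,V_r\rangle$ for large $r$. Likewise $V\subset\langle V_{-r},\dots,V_{-1}\rangle$. Hence $N=\langle V_{-r},\dots,V_r\rangle$. ∎

**Proposition 4.3.** *Let $G\in\mathcal T$. Suppose that every discrete quotient of every compactly generated open normal subgroup of $G$ is virtually nilpotent. Then $G$ has a bounded series.*

*Proof.* After factoring out a compact normal subgroup, we may assume that $G$ is second countable (Kakutani–Kodaira).

**Step 1. If $G$ is totally disconnected, it has a compact open normal subgroup.**

Let $H$ be a compactly generated open normal subgroup of $G$, and let $\operatorname{Res}H$ be the intersection of the open normal subgroups of $H$. A compactly generated, residually discrete group has a compact open normal subgroup [CM1, Corollary 4.1]. A finitely generated virtually nilpotent group has a largest finite normal subgroup. Hence $H/\operatorname{Res}H$ has a largest compact normal subgroup, and it is open.

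Let $H^\flat$ be its preimage in $H$. This subgroup is open and characteristic. Every open normal subgroup of $H$ meets $H^\flat$ in a subgroup of finite index in $H^\flat$.

By Lemma 4.2(b), $H=G^\flat$ is compactly generated. Then $H^\flat$ is open and normal in $G$, so it has finite index in $G^\flat=H$. Thus $H/\operatorname{Res}H$ is compact, and $H$ has no infinite discrete quotient. By Lemma 4.2(a) and Theorem B, $H$ is compact.

**Step 2. Reduction to Lie groups.**

Applying Step 1 to $G/G^\circ$ gives an open, normal, almost connected subgroup of $G$. By the structure theory of almost connected groups, this subgroup has a largest compact normal subgroup, with Lie quotient. Factoring it out, we may assume that $G$ is a Lie group in $\mathcal T$ with $G/G^\circ$ virtually nilpotent.

**Step 3. Every such Lie group has a bounded series.**

We use induction on the dimension. In dimension zero, use the upper central series of a torsion-free nilpotent normal subgroup of finite index. If $G$ has a compact normal subgroup of positive dimension, factor it out. Assume now that neither case holds.

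Let $R$ be the radical of $G^\circ$. By amenability, $G^\circ/R$ is compact semisimple, so $R\ne1$. The last nontrivial term of the closed derived series of $R$ contains no torus, and is therefore a vector group. Let $V$ be a minimal nonzero $G$-invariant subspace of it. By induction, $G/V$ has a bounded series. It remains to show that $G$ acts boundedly on $V$.

The centralizer of $G^\circ/R$ in $G/R$ is discrete, cocompact, finitely generated and virtually nilpotent. This holds because $G^\circ/R$ has finite centre and finite outer automorphism group. Pulling back a characteristic nilpotent subgroup of finite index gives a closed, cocompact, solvable normal subgroup $P$ of $G$. Passing to a finite-index subgroup, still normal in $G$, we may assume that the image of $P$ in $GL(V_{\mathbb C})$ is Zariski connected.

By the Lie–Kolchin theorem, $P$ has a weight vector. The sum of its weight spaces is invariant under $G$ and under complex conjugation, so it equals $V_{\mathbb C}$. If all weights have modulus $1$, then $P$ acts boundedly, and hence so does $G$.

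Otherwise, fix a weight $\chi$ with $|\chi|\not\equiv1$. Write $V=V'\oplus V''$, where $V'$ collects the weights of modulus $|\chi|$ and $V''$ collects the others. An open finite-index subgroup $G'\supset P$ preserves both summands. By Lemma 4.2(a), both $G'/V''$ and $G'/V$ are unimodular. So $G'$ preserves Lebesgue measure on $V'$. This contradicts $|\chi|\not\equiv1$. ∎

**Proof of Theorem C.** By Lemma 4.1 and Proposition 4.3, some compactly generated open normal subgroup has a discrete quotient that is not virtually nilpotent. Its growth is subexponential, and is not polynomial by Gromov's theorem [Gr]. ∎

## 5. Wiener's lemma without weights

**Proposition 5.1.** *If $G$ has a bounded series, then $L^1(G,B)$ is spectral invariant in $B\rtimes G$ for every C\*-dynamical system.*

We induct along the series, as Ludwig [Lu] and Losert [Lo2] do for $B=\mathbb C$. The inductive step applies the sup-norm estimate of [Sc, Lemma 7.4] one coset at a time.

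*Proof.* For a Hilbert space $\mathcal H$, let $\mathcal C(G,\mathcal H)$ be the convolution algebra of compactly supported, strongly continuous functions $G\to\mathcal B(\mathcal H)$. Let $\mathcal L(G,\mathcal H)$ be its completion in the norm $\|f\|_1=\int\|f(x)\|\,dx$; the integrand is lower semicontinuous. Put $\lambda(f)=\int f(x)\otimes\lambda(x)\,dx$, and use the same notation for operator-valued measures. Writing $r$ for spectral radius, we prove

$$r(f)\le\|\lambda(f)\|\qquad\text{for all }\mathcal H\text{ and all }f\in\mathcal L(G,\mathcal H). \tag{5.1}$$

This is clear for the trivial group. Otherwise let $N=N_1$ be the first term of the series. Conjugation by $G$ preserves the Haar measure $m_N$. Define

$$f_N(xN)=\int_Nf(xy)\otimes\lambda(xy)\,dm_N(y).$$

This gives a contractive homomorphism $\mathcal L(G,\mathcal H)\to\mathcal L(G/N,\mathcal H\otimes L^2(G))$. Fell's absorption principle gives $\|\lambda(f_N)\|=\|\lambda(f)\|$. It suffices to prove

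$$r(f)\le\|f_N\|_1. \tag{5.2}$$

Indeed, applying (5.2) to the powers of $f$ gives $r(f)\le r(f_N)$, and (5.1) then follows by induction.

Fix $\epsilon>0$ and write $f=a+h$, with $a\in\mathcal C(G,\mathcal H)$ and $\|h\|_1\le\epsilon$. Choose a compact $G$-invariant neighbourhood $\Omega$ of $1$ in $N$ containing $N\cap(\operatorname{supp}a)^{-1}\operatorname{supp}a$. Then $m_N(\Omega^n)$ grows at most polynomially.

Let $v$ be a word, possibly empty, with $j$ letters $a$ and $l$ letters $h$. We claim that

$$\|a*v*a\|_1\le C_a\,m_N(\Omega^{j+2})\,\|a_N\|_1^j\,\|h\|_1^l, \tag{5.3}$$

where $C_a$ depends only on $a$ and $\Omega$. By continuity, we may assume $h\in\mathcal C(G,\mathcal H)$.

For a coset $c=xN$, let $a_c$ be the operator-valued measure $a(xy)\,dm_N(y)$ on $c$. It is carried by a translate of $\Omega$, and $\lambda(a_c)=a_N(c)$. As measures,

$$a=\int_{G/N}a_c\,dc,\qquad h=\int_Gh(z)\delta_z\,dz .$$

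Thus $a*v*a$ is an integral of measures $a_c*\nu*a_{c'}$. Here $\nu$ is a convolution, in a fixed order, of $a_{c_1},\dots,a_{c_j}$ and $h(z_1)\delta_{z_1},\dots,h(z_l)\delta_{z_l}$. Each $\nu$ is carried by a single coset, and

$$\|\lambda(\nu)\|\le\prod_i\|a_N(c_i)\|\prod_i\|h(z_i)\| .$$

Because $\Omega$ is $G$-invariant, $a_c*\nu*a_{c'}$ is carried by a translate of $\Omega^{j+2}$, however large the $z_i$ are.

We next bound the density of this measure with respect to $m_N$. Convolution by $\nu$ maps $L^2(c',\mathcal H)$ into the corresponding space of another coset. Right translations show that the norm of this map does not depend on $c'$. Since $\lambda(\nu)$ is the direct integral of these maps, their common norm is $\|\lambda(\nu)\|$.

For a unit vector $\zeta$, the restriction of $a(\cdot)\zeta$ to $c'$ has $L^2$-norm at most $\|a\|_\infty m_N(\Omega)^{1/2}$. Apply $\nu$, and then use the Cauchy–Schwarz inequality for convolution with $a_c$. This shows that the density of $a_c*\nu*a_{c'}$ has norm at most $\|a\|_\infty^2m_N(\Omega)\|\lambda(\nu)\|$ at every point.

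Integrating over the support and over all the parameters proves (5.3), since $c$ and $c'$ range over a fixed compact set.

Put $\alpha=\|f_N\|_1+\epsilon\ge\|a_N\|_1$. Consider a word of length $n$ in $a$ and $h$ containing $j$ letters $a$. Its norm is at most $C\,m_N(\Omega^n)\alpha^j\epsilon^{n-j}$, with $C$ independent of the word. For $j\ge2$, remove the initial and final letters $h$ and use (5.3). For $j\le1$, use submultiplicativity. Summing over all words gives

$$\|f^n\|_1\le C\,m_N(\Omega^n)(\alpha+\epsilon)^n .$$

Hence $r(f)\le\|f_N\|_1+2\epsilon$. This proves (5.2), and therefore (5.1).

Finally, take a covariant representation $(\sigma,u)$ of $(B,G)$ on $\mathcal H$ with $\sigma$ faithful. The formula $\tilde f(x)=\sigma(f(x))u_x$ defines an isometric homomorphism $L^1(G,B)\to\mathcal L(G,\mathcal H)$. The map $f\mapsto\lambda(\tilde f)$ is the integrated form of $(\sigma\otimes1,u\otimes\lambda)$. So (5.1) gives $r(f)\le\|f\|_{B\rtimes G}$.

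Suppose that an element $x$ of the unitization of $L^1(G,B)$ is invertible in the unitization of $B\rtimes G$. By density, there is $y$ in the former algebra such that $1-xy$ and $1-yx$ lie in $L^1(G,B)$ and have C\*-norm less than $1$. Their spectral radii are then less than $1$. So $xy$ and $yx$, and hence $x$, are invertible in the unitization of $L^1(G,B)$. ∎

## 6. Proof of Theorem A

**(1)⇒(2).** By Gromov's theorem, $G$ satisfies the hypotheses of Proposition 4.3. Apply Proposition 5.1.

**(2)⇒(3)** is trivial.

**(3)⇒(4).** Taking $B=\mathbb C$ shows that $G$ is Hermitian. To bound the growth, let $U$ be a compact symmetric generating neighbourhood, with word length $|\cdot|$. Choose a continuous $\phi\ge0$ supported in $U$, with $\|\phi\|_2=1$ and $\phi(1)>0$. Then $\xi_x(y)=\Delta(x)^{-1/2}\phi(yx^{-1})$ is a unit vector in $L^2(G)$, supported in $Ux$.

Let $I$ be the set of finite sequences $p=(x_0,\dots,x_n)$ such that $x_0=1$, $|x_{j+1}x_j^{-1}|\le5$, and the sets $Ux_j$ are disjoint. Let $B$ be the commutative C\*-algebra of bounded functions on $I\times G$ on which left translation by $G$ is norm continuous. For each $p\in I$, there is a \*-representation

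$$(T_p(f)\xi)(x)=\int f(g)(p,x)\,\xi(g^{-1}x)\,dg$$

of $C_c(G,B)$ on $L^2(G)$. Its integral kernel is $f(xy^{-1})(p,x)\Delta(y)^{-1}$, so these representations are jointly faithful. Define

$$f(g)(p,x)=\Delta(g^{-1}x)\sum_{j<n}\xi_{x_{j+1}}(x)\,\xi_{x_j}(g^{-1}x).$$

At each point at most one summand is nonzero. That summand is a fixed continuous function of $g$, $xx_j^{-1}$ and $x_{j+1}x_j^{-1}$, and all three range over fixed compact sets. Hence $f\in C_c(G,B)$.

Each $T_p(f)=\sum_j|\xi_{x_{j+1}}\rangle\langle\xi_{x_j}|$ is a partial isometry. So $f*f^**f=f$, and $\|f\|_{B\rtimes G}\le1$. By (3), $\|f^n\|_1\le e^{o(n)}$.

Let $n\ge1$ and $3n\le|g|\le3n+2$. Subdividing a shortest word for $g$ gives $p=(x_0,\dots,x_n)\in I$ with $x_n=g$. Then $T_p(f^n)=|\xi_g\rangle\langle\xi_1|$, so $f^n(g)(p,g)=\phi(1)^2\Delta(g)^{-1/2}$. Therefore

$$\int_{3n\le|g|\le3n+2}\Delta(g)^{-1/2}\,dg\le\phi(1)^{-2}\|f^n\|_1 .$$

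It follows that $\int_{U^n}\Delta^{-1/2}dm\le e^{o(n)}$. Integrating over the sets $g^nU$ shows that $\Delta\equiv1$. Thus $G$ has subexponential growth.

**(4)⇒(1).** The Hermitian property passes to open subgroups and quotients. By Proposition 4.3 and Lemma 4.1, it remains only to apply Omland's theorem [Om] that a finitely generated Hermitian group is virtually nilpotent. For completeness, here is a variant of his argument.

A finitely generated group that is not virtually nilpotent has a nontrivial quotient $\Gamma$ in which all nontrivial conjugacy classes are infinite [DM]. By B. H. Neumann's lemma on coset covers, for every finite $F\subset\Gamma$ there is $g$ such that $(x,y)\mapsto xgy$ is injective on $F\times F$. Hence $\sup_g\|a\delta_ga\|_1=\|a\|_1^2$ for all $a\in\ell^1(\Gamma)$.

Suppose that $\Gamma$ is Hermitian. The $\ell^1$-norm and the C\*-norm are inequivalent, since infinite-dimensional C\*-algebras contain $c_0$. So there is an invertible $x_0\in\ell^1(\Gamma)$ with $\|x_0^{-1}-1\|_{C^*}\le\frac12$ and $M_0=\|x_0^{-1}\|_1\ge100$. Every $x$ with $\|x-x_0\|_1\le\frac12$ is invertible in $C^*(\Gamma)$, and hence in $\ell^1(\Gamma)$.

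Given $x_n$, put $M_n=\|x_n^{-1}\|_1$, and choose $g$ with $\|x_n^{-1}\delta_gx_n^{-1}\|_1\ge M_n^2/2$. Cauchy's estimate for $z\mapsto(x_n+z\delta_g)^{-1}$ gives $x_{n+1}=x_n+z\delta_g$ with $|z|=4/M_n$ and $M_{n+1}\ge2M_n$. The total displacement is at most $8/M_0$. So $x_n$ converges to an invertible element while $\|x_n^{-1}\|_1\to\infty$, which is impossible.

**(1)⇒(5)** is Jaworski's theorem [Ja]; see also [JR, §1].

**(5)⇒(1).** Every discrete quotient of a compactly generated open subgroup of $G$ is finitely generated and satisfies (CD). It is therefore virtually nilpotent by [FHTV]. Apply Proposition 4.3 and Lemma 4.1. ∎
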